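\documentclass[a4paper, fleqn]{article}
\usepackage[english]{babel}
\usepackage{amsmath, amssymb, amsthm, fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\Res}{Res}

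\begin{document}

\title{BULK UNIVERSALITY FOR PRODUCTS OF ZONAL POLYNOMIALS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Littlewood--Richardson coefficients of zonal polynomials define a random particle system on $\Z$. Its limit shape and global fluctuations are known. In this article we determine its local statistics, both in the real and in the quaternionic case. We prove that, for arbitrary factors with non-degenerate limit shapes, the particles converge around all but $o(n)$ sites of the bulk to an explicit Pfaffian process that depends only on the local density. An example shows that exceptional sites do occur. Along the way we prove a uniqueness theorem for the Gibbs measures of the discrete log-gases with $\beta=1$ and $\beta=4$.
\end{abstract}

\tableofcontents

\section{Introduction and statement of results}

\subsection{Introduction}

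The product of two spherical functions of a compact symmetric space is a convex combination of spherical functions, so it defines a random highest weight. For $U(n)/O(n)$ and $U(n)/Sp(n/2)$ the spherical functions are zonal polynomials, that is, Jack polynomials with parameter $\theta=\frac12$ and $\theta=2$. The probabilities are their normalized Littlewood--Richardson coefficients. The random highest weight is a lattice counterpart of the spectrum of a sum of two randomly rotated real symmetric or quaternionic self-dual matrices (e.g., see \cite{CoZu}).

The global behavior as $n\to\infty$ is well understood. For tensor products of representations of $U(n)$ the link with free convolution goes back to Biane \cite{Bi1}, and Bufetov and Gorin \cite{BuGo} found the limit shape when the highest weights are of order $n$. For zonal polynomials, Huang \cite{Hu} proved a law of large numbers and a central limit theorem.

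Much less is known about individual particles. For sums of random matrices, bulk universality was proved by Che and Landon \cite{ChLa}. On the lattice, with Schur polynomials in place of zonal polynomials, there are results on non-colliding random walks \cite{GoPe} and on the edge of multiple tensor products \cite{Ah}. For $\theta=\frac12$ and $\theta=2$ Pfaffian formulas are available for ensembles with an explicit weight \cite{BoSt}, but a product of two general zonal polynomials is not given in that form. To my knowledge, no local limit theorem was known for such products.

We prove such a theorem, assuming nothing about the two factors except their size and their limit shapes. This is Theorem \ref{thm:main}. In Section \ref{sec:rev} we show that the random highest weight is approximately reversible under jumps of a single particle. In Section \ref{sec:gibbs} we identify the measures on infinite configurations for which this reversibility is exact. The two are combined in Section \ref{sec:proof}, and Section \ref{sec:examples} contains examples. We do not treat other values of $\theta$, and we obtain no rate of convergence.

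\subsection{Set up}

Fix $\eps\in\{1,-1\}$. For $\eps=1$ let $J$ be the $n\times n$ identity matrix. For $\eps=-1$ let $n$ be even and let $J$ be the standard real symplectic matrix. The group $H=\{g\in U(n): g^TJg=J\}$ is $O(n)$ in the first case and $Sp(n/2)$ in the second.

A \textit{signature} is a sequence of integers $\kappa_1\geq\dots\geq\kappa_n$, and $V_\kappa$ is the corresponding irreducible representation of $U(n)$. We call $\kappa$ \textit{spherical} if $V_\kappa$ contains an $H$-fixed unit vector $v_\kappa$, which is then unique up to a phase. For $\eps=1$ this means that all $\kappa_i$ are even. For $\eps=-1$ it means that $\kappa_1=\kappa_2$, $\kappa_3=\kappa_4$, and so on. The spherical function $\Phi_\kappa(g)=\langle v_\kappa,gv_\kappa\rangle$ is a normalized Jack polynomial with $\theta=\frac12$ or $\theta=2$ respectively (see \cite[Chapter VII]{Ma}). Given spherical $\lambda$ and $\mu$, we study the probability measure $\PP$ defined by
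\begin{align}\label{eq:defP}
\Phi_\lambda\Phi_\mu=\sum_\kappa \PP(\kappa)\Phi_\kappa .
\end{align}

We view $\kappa$ as a system of $n$ \textit{particles} $x_i=x_i(\kappa)=\kappa_i-i+1$. The other integers are \textit{holes}. Let $D(\kappa)$ be the set of holes if $\eps=1$ and the set of particles if $\eps=-1$. A \textit{run} is a maximal set of consecutive elements of $D(\kappa)$. When $\kappa$ is spherical every finite run has even length, so it splits in a unique way into pairs $\{a,a+1\}$. We call such a pair a \textit{dimer at $a$}.

The function
\begin{align}\label{eq:Y}
Y_\kappa(z)=\prod_{i=1}^n\frac{z-x_i+1}{z-x_i}
\quad\text{ satisfies }\quad
Y_\kappa(z)=1+\sum_{c\in\Z}\frac{n\,w^+_\kappa(c)}{z-c},\qquad
\frac1{Y_\kappa(z)}=1-\sum_{c\in\Z}\frac{n\,w^-_\kappa(c)}{z-c}.
\end{align}
By Weyl's dimension formula the weights are
\begin{align*}
w^+_\kappa(x_i)=\frac{\dim V_{\kappa+e_i}}{n\dim V_\kappa},\qquad
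w^-_\kappa(x_i-1)=\frac{\dim V_{\kappa-e_i}}{n\dim V_\kappa},
\end{align*}
and they vanish at all other sites. Here $e_i$ is the $i$-th unit vector, and the dimension is $0$ for a sequence that is not a signature. The probability measures $\nu^\pm_\kappa=\sum_c w^\pm_\kappa(c)\delta_{c/n}$ are Perelomov--Popov measures, see \cite{BuGo}.

\begin{assumption}\label{as:main}
The spherical signatures $\lambda$ and $\mu$ depend on $n$, and $\max_i(|\lambda_i|+|\mu_i|)=\mathcal O(n)$. The measures $\nu^+_\lambda$ and $\nu^+_\mu$ converge weakly to measures $\alpha$ and $\beta$, neither of which is a point mass.
\end{assumption}

By \eqref{eq:Y}, the convergence is equivalent to convergence of the empirical measures of the points $x_i/n$. A point mass corresponds to the limit shape of a one-dimensional representation.

We write $G_\nu(z)=\int (z-t)^{-1}d\nu(t)$ and we put
\begin{align*}
Y(z)=1+G_{\alpha\boxplus\beta}(z),\qquad \im z>0,
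\end{align*}
where $\boxplus$ is free convolution. An open interval $I$ is \textit{in the bulk} if $Y$ continues analytically across $I$ and $\im Y<0$ on $I$. The limiting density of particles is $\varrho(t)=-\frac1\pi\arg Y(t+i0)$. By \cite[Theorem 4.1]{Be}, the measure $\alpha\boxplus\beta$ has no singular continuous part, and its density is analytic on an open set that carries the absolutely continuous part. It also has only finitely many atoms. Hence the intervals in the bulk cover $\{0<\varrho<1\}$ up to a null set. The limiting density of $D(\kappa)$ is
\begin{align*}
\rho(t)=1-\varrho(t)\quad\text{ if }\eps=1,\qquad\qquad \rho(t)=\varrho(t)\quad\text{ if }\eps=-1 .
\end{align*}

\subsection{The issue with local statistics}

There is no usable formula for $\PP(\kappa)$ when $\lambda$ and $\mu$ are arbitrary. Nor is there a Brownian motion that could be run for a short time, as is done for matrices in \cite{ChLa}. We therefore look for information on \textit{ratios} of probabilities.

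The $H$-invariance of $v_\mu$ produces a Markov chain on spherical signatures that is reversible for $\PP$. In each step one particle jumps to the right and another one to the left. We do not know the rates of this chain. However, the two particles are typically far apart, and after summing over the second particle the rate of the first is $w^\pm_\kappa$ times a slowly varying factor. As in Shnirelman's quantum ergodicity theorem, this statement about almost every single particle follows from a global limit. The outcome is an approximate version of the detailed balance that underlies Nekrasov's equation for discrete $\beta$-ensembles \cite{BoGoGu}.

It then remains to match the local and the global scale. We show that $Y_\kappa$ is close to its global limit already at a large constant distance from the real line. This fixes the behavior at infinity of the local limit, which is enough to determine it.

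\subsection{Main result}

For $0<\rho<1$ and $x,y\in\Z$ we define the antisymmetric kernel
\begin{align}\label{eq:S}
S_\rho(x,y)=\frac1{2\pi}\int_0^{\pi\rho}\frac{\sin((y-x)s)}{\sin s}\,ds .
\end{align}
Given integers $a_1<\dots<a_r$, we write $\Pf_a S$ for the Pfaffian of the $2r\times2r$ matrix $(S(u,v))$, where $u$ and $v$ run through the list $a_1,a_1+1,\dots,a_r,a_r+1$.

\begin{theorem}[\textbf{main result}]\label{thm:main}
Suppose that Assumption \ref{as:main} holds, and let $\kappa$ be distributed according to \eqref{eq:defP}. Let $I$ be an interval in the bulk and let $I_0\subset I$ be a compact interval. Then for all integers $a_1<\dots<a_r$ we have
\begin{align}\label{eq:main}
\lim_{n\to\infty}\frac1n\sum_{x\in\Z\cap nI_0}\Big|\PP\big(D(\kappa)\text{ has dimers at }x+a_1,\dots,x+a_r\big)-\Pf_a S_{\rho(x/n)}\Big|=0 .
\end{align}
\end{theorem}

These probabilities determine the local law of the particles. Since the absolute value is inside the sum, \eqref{eq:main} gives convergence around each individual site, apart from $o(n)$ exceptions. The exceptions cannot be removed in general, as we show in Section \ref{sec:rect}.

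The limit is a lattice version of the symplectic sine process. The real and the quaternionic case differ only by an exchange of particles and holes. Notice that $S_\rho(x,x+1)=\rho/2$, and that $S_\rho(x,y+1)-S_\rho(x,y-1)$ is the discrete sine kernel.

\section{Approximate reversibility}\label{sec:rev}

Throughout this section the conditions of Theorem \ref{thm:main} are in force. On $I$ we define the smooth positive function
\begin{align*}
q(t)=|Y(t)|^{-2}.
\end{align*}
If $\kappa$ is spherical and $w^+_\kappa(c)>0$, then we define a spherical signature $\kappa^c$. For $\eps=1$ we move the particle at $c$ to $c+2$. For $\eps=-1$ we move the particle at $c-1$ to $c+1$. In both cases one dimer is shifted by one step. We call such a change, or its inverse, an \textit{elementary move}. The goal of this section is the following result.

\begin{proposition}\label{prop:rev}
Let $F_c$, $c\in\Z\cap nI_0$, be functions on spherical signatures with $|F_c|\leq1$. Suppose that $F_c$ changes by at most $\delta$ under any elementary move at distance at least $\frac12\sqrt n$ from $c$. Then
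\begin{align}\label{eq:rev}
\E\sum_{c\in\Z\cap nI_0}\Big(q(c/n)\,w_\kappa^+(c)F_c(\kappa^c)-w^-_\kappa(c+\eps)F_c(\kappa)\Big)=\mathcal O(\delta)+o(1)
\end{align}
as $n\to\infty$. The error terms are uniform in the choice of the $F_c$.
\end{proposition}

\subsection{Definition of the operator matrices}

Let $V=V_\lambda\otimes V_\mu$ and $\psi=v_\lambda\otimes v_\mu$. We denote by $\Pi_\kappa$ the projection on the component of $V$ of type $\kappa$, and we put $\psi_\kappa=\Pi_\kappa\psi$. This vector is $H$-fixed, so it vanishes unless $\kappa$ is spherical, and $\PP(\kappa)=\|\psi_\kappa\|^2$.

Let $\pi_1,\pi_2$ be the actions of $\mathfrak{gl}_n$ on the two factors of $V$, and let $\pi=\pi_1+\pi_2$. We view an operator $T$ on $V\otimes\mathbb C^n$ as a matrix with entries $T_{ab}\in\operatorname{End}V$. Transposes and traces refer to the matrix indices only. In particular $\tr T=\frac1n\Tr T=\frac1n\sum_aT_{aa}$ is an operator on $V$. We have
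\begin{align}\label{eq:HS}
\|\tr T\|\leq\|T\|,\qquad \sum_{a,b}\|T_{ab}\chi\|^2\leq n\|T\|^2\|\chi\|^2\quad(\chi\in V).
\end{align}
We call $T$ \textit{invariant} if it commutes with $U(n)$. Then $\tr T$ commutes with $U(n)$ as well.

With $e_{ab}$ the matrix units, we define invariant self-adjoint operators by
\begin{align*}
A_{ab}=\tfrac1n\pi_1(e_{ba}),\qquad B_{ab}=\tfrac1n\pi_2(e_{ba}),\qquad C=A+B .
\end{align*}
For a scalar matrix $M$ we have $\pi_2(M)=n\Tr(MB)$ and, entry by entry,
\begin{align}\label{eq:cov}
[\pi_2(M),A]=0,\qquad [\pi_2(M),B]=[\pi(M),B]=BM-MB .
\end{align}
The values of the quadratic Casimir operator give
\begin{align}\label{eq:eig}
nC=x_i(\kappa)\ \text{ on }V_{\kappa+e_i}\subset V_\kappa\otimes\mathbb C^n,\qquad
nC^T=x_i(\kappa)+n-1\ \text{ on }V_{\kappa-e_i}\subset V_\kappa\otimes(\mathbb C^n)^* .
\end{align}
The same applies to $A$ and $B$, so all three have bounded norm. By Schur's lemma, $\tr C^j$ acts on the component of type $\kappa$ as the $j$-th moment of $\nu^+_\kappa$. Likewise $\tr A^j$ and $\tr B^j$ are the moments of $\nu^+_\lambda$ and $\nu^+_\mu$.

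We put $T^\sharp=JT^TJ^{-1}$. The complexified Lie algebra of $H$ is $\{M:M^\sharp=-M\}$, so that
\begin{align}\label{eq:sym}
B_{ab}\psi=(B^\sharp)_{ab}\psi\qquad\text{for all }a,b .
\end{align}

\subsection{Asymptotic freeness}

Let $\sa,\sbb$ be free self-adjoint variables with laws $\alpha,\beta$ for a trace $\tau$, and let $\scc=\sa+\sbb$. For a word $T$ in $A,B$ we write $\tau(T)$ for the trace of the same word in $\sa,\sbb$. Freeness implies that the liberation gradient vanishes \cite{Vo}, which means that
\begin{align}\label{eq:SD}
\sum_{T=T_1BT_2}\big(\tau(T_1B)\tau(T_2)-\tau(T_1)\tau(BT_2)\big)=0 .
\end{align}
The sum is over the occurrences of $B$ in $T$. The next lemma is an analogue, for the vector $\psi$, of the asymptotic freeness with respect to the normalized trace of $V$ that was conjectured in \cite{BuGo} and proved in \cite{CoNoSn}.

\begin{lemma}\label{lem:free}
For every word $T$ in $A,B$ we have $\|(\tr T)\psi-\tau(T)\psi\|\to0$ as $n\to\infty$.
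\end{lemma}

\begin{proof}
Let $W(T)$ be the left-hand side of \eqref{eq:SD} with $\tau$ replaced by $\tr$. By \eqref{eq:cov},
\begin{align}\label{eq:der}
[\pi_2(M),T]=\sum_{T=T_1BT_2}(T_1BMT_2-T_1MBT_2).
\end{align}
Taking $M=e_{ab}$ and summing the $(a,b)$ entries yields
\begin{align}\label{eq:ward}
\sum_{a,b}[\pi_2(e_{ab}),T_{ab}]=n^2W(T),\qquad\text{that is,}\qquad \tr(BT)-\tr(TB)=W(T).
\end{align}
If we take $M=e_{ab}^\sharp$ instead, then we get terms of the form $\sum_{a,b}(T'J)_{ab}(J^{-1}T'')_{ab}$. These have norm $\mathcal O(n)$ by \eqref{eq:HS} and Cauchy--Schwarz. The operators $L_{ab}=\pi_2(e_{ab}-e_{ab}^\sharp)$ annihilate $\psi$, and $L_{ab}^*=L_{ba}$. With $W=W(T)$ we infer that
\begin{align*}
n^2\|W\psi\|^2=\sum_{a,b}\big\langle W\psi,[L_{ab},T_{ab}]\psi\big\rangle+\mathcal O(n)
=\sum_{a,b}\big\langle[L_{ba},W]\psi,T_{ab}\psi\big\rangle+\mathcal O(n).
\end{align*}
By \eqref{eq:der} each $[L_{ba},W]$ has norm $\mathcal O(1)$. So the last sum is $\mathcal O(n^{3/2})$ by \eqref{eq:HS}, and $W(T)\psi\to0$.

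We now use induction on the length of $T$. Powers of a single letter are covered by Assumption \ref{as:main}. By \eqref{eq:ward} and its analogue for $A$, a cyclic rotation of $T$ changes $(\tr T)\psi$ by $o(1)$. Hence we may assume that $T$ starts with $A$ and ends with $B$. Then $W(T)$ is $\tr T$ plus a signed sum of products of traces of shorter words. Comparing $W(T)\psi\to0$ with \eqref{eq:SD} completes the induction.
\end{proof}

Taking powers of $C$, we recover the law of large numbers of \cite{Hu}. Namely, in probability,
\begin{align}\label{eq:LLN}
\nu^\pm_\kappa\to\nu^\pm,\qquad\text{where}\quad G_{\nu^+}=Y-1,\quad G_{\nu^-}=1-1/Y .
\end{align}
Taking imaginary parts shows that $d\nu^-=q\,d\nu^+$ on $I$.

\begin{remark}\label{rem:dual}
Replacing $\pi_j(M)$ by $-\pi_j(M^T)$ replaces all representations by their duals. It preserves the $H$-invariance of $\psi$ and turns $B$ into $-B^T$. A signature $\kappa$ becomes $(-\kappa_n,\dots,-\kappa_1)$, and $Y_\kappa(z)$ becomes $1/Y_\kappa(-n-z)$. Thus $\nu_\kappa^+$ and $\nu^-_\kappa$ are exchanged up to the reflection $t\mapsto-1-t$. Assumption \ref{as:main} is preserved, and $-1-I$ is in the bulk of the dual problem. Every statement about $w^+$ therefore has a counterpart for $w^-$.
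\end{remark}

\subsection{The jump rates}

For spherical $\kappa$ and $\sigma=\kappa+e_i-e_j$ with $i\neq j$, we define
\begin{align*}
\mm(\kappa,\sigma)=\frac1n\sum_{a,b}\|\Pi_\sigma B_{ab}\psi_\kappa\|^2 .
\end{align*}
This is $0$ if $\sigma$ is not a signature, and the sum over all $\kappa,\sigma$ is at most $\|B\|^2$. To evaluate these numbers we first need a computation with free variables.

We recall the subordination theorem \cite{Bi2, Be}. There are analytic self-maps $\omega_1,\omega$ of the upper half-plane such that $G_{\alpha\boxplus\beta}=G_\alpha\circ\omega_1=G_\beta\circ\omega$ and $\omega_1(z)+\omega(z)=z+1/G_{\alpha\boxplus\beta}(z)$. Moreover,
\begin{align}\label{eq:sub}
\tau\big(T(z-\scc)^{-1}\big)=\tau\big(T(\omega(z)-\sbb)^{-1}\big)\qquad\text{for every continuous function $T$ of $\sbb$.}
\end{align}

The function $\omega$ extends continuously to $I$, with values in the open upper half-plane. Indeed, as $z\to t\in I$ the value $G_{\alpha\boxplus\beta}(z)$ has a non-real limit, so $\omega_1$ and $\omega$ stay bounded. A real limit point of $\omega$ would give a limit point $\zeta$ of $\omega_1$ with $\im(1/G_\alpha(\zeta))=\im\zeta>0$, and this forces $\alpha$ to be a point mass. So the cluster set of $\omega$ at $t$ is a connected subset of a level set of $G_\beta$ in the open half-plane. Hence it is a single point.

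For $t\in I$ and a real polynomial $T$ in $\sbb$ we may thus define
\begin{align*}
\langle T\rangle_t=\frac{\tau(T|\omega(t)-\sbb|^{-2})}{\tau(|\omega(t)-\sbb|^{-2})},\qquad
v(t)=\langle\sbb^2\rangle_t-\langle\sbb\rangle_t^2 .
\end{align*}
The function $v$ is continuous. It is positive because $\beta$ is not a point mass. For a self-adjoint $T$, let $M_T$ be the positive measure on $\R^2$ with $\int f(s)g(s')\,dM_T=\tau(f(\scc)Tg(\scc)T)$.

\begin{lemma}\label{lem:diag}
Let $T$ be a real polynomial in $\sbb$. Let $f\in C_c(I)$ be real, with $f(t)=\langle T\rangle_t$ on $I_0$. Then $M_{T-f(\scc)}$ gives no mass to $\{(s,s):s\in I_0\}$.
\end{lemma}

\begin{proof}
Write $R=(z-\scc)^{-1}$ and $r=(\omega(z)-\sbb)^{-1}$. Identity \eqref{eq:SD} says that $\tau\otimes\tau$ vanishes on the range of the derivation with $\sa\mapsto0$ and $\sbb\mapsto\sbb\otimes1-1\otimes\sbb$. By analytic continuation from large $|z|$ it applies to $RTR^*U$, where $U$ is a continuous function of $\sbb$. Using \eqref{eq:sub}, we get
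\begin{align*}
\tau(r)\,\tau\big(RTR^*Ur^{-1}\big)=\tau(r)\,\tau(TUr^*)+\tau(Ur^*)\Big(\tau\big(RTR^*(\overline{\omega(z)}-\sbb)\big)-\tau(Tr)\Big).
\end{align*}
Replacing $U$ by $Ur$ gives $\tau(RTR^*U)=\tau(TU|r|^2)+\Lambda\,\tau(U|r|^2)$, where $\Lambda$ does not depend on $U$. For $U=1$ the left-hand side is $\frac{\im\omega(z)}{\im z}\tau(T|r|^2)$ by \eqref{eq:sub}. This determines $\Lambda$, and $U=T$ yields
\begin{align}\label{eq:two}
\tau(RTR^*T)=\tau(T^2|r|^2)+\Big(\frac{\im\omega(z)}{\im z}-1\Big)\frac{\tau(T|r|^2)^2}{\tau(|r|^2)} .
\end{align}
Put $z=t+iy$, multiply \eqref{eq:two} by $y/\pi$, integrate against $\chi\in C_c(I)$ and let $y\downarrow0$. The kernel
\begin{align*}
\frac y\pi\int\frac{\chi(t)\,dt}{(t+iy-s)(t-iy-s')}
\end{align*}
is bounded. It tends to $\chi(s)$ if $s=s'$ and to $0$ otherwise. The density of $\nu^+$ on $I$ is $\frac1\pi\tau(|r|^2)\im\omega$. We conclude that the diagonal part of $M_T$ over $I$ is $\langle T\rangle_s^2\,d\nu^+(s)$.

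By \eqref{eq:sub} we also have $\tau(T\chi(\scc))=\int\chi(s)\langle T\rangle_s\,d\nu^+(s)$. So the diagonal part of $M_{T-f(\scc)}$ over $I$ is $(\langle T\rangle_s-f(s))^2d\nu^+(s)$.
\end{proof}

\begin{lemma}\label{lem:rates}
As $n\to\infty$ we have
\begin{align}\label{eq:rates}
&\sum_\kappa\sum_{i:\,x_i\in nI_0}\Big|\sum_{j\neq i}\mm(\kappa,\kappa+e_i-e_j)-v(x_i/n)\,\PP(\kappa)\,w^+_\kappa(x_i)\Big|\to0,\\ \label{eq:near}
&\sum_\kappa\sum_{i:\,x_i\in nI_0}\ \sum_{j:\,0<|x_i-x_j|\leq2\sqrt n}\mm(\kappa,\kappa+e_i-e_j)\to0 .
\end{align}
\end{lemma}

\begin{proof}
We use the seminorm $\|T\|_\psi^2=\langle\psi,\tr(T^*T)\psi\rangle$. Let $Q=Q_{\kappa,i}$ be the projection on the part of $\Pi_\kappa V\otimes\mathbb C^n$ of type $\kappa+e_i$. By Schur's lemma $\|Q\|_\psi^2=\PP(\kappa)w_\kappa^+(x_i)$, and these numbers add up to $1$.

Let $T$ be invariant and let $Q\neq Q'$ be two such projections. Then $\tr(QTQ')=0$. Indeed, $QTQ'=0$ unless $\kappa+e_i=\kappa'+e_{i'}$, and its trace vanishes unless $\kappa=\kappa'$. For self-adjoint invariant $T$ and $g\geq0$, it follows that
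\begin{align*}
\big\langle\psi,\tr\big(h(C)Tg(C)T\big)\psi\big\rangle=\sum_{\kappa,i}h(x_i/n)\,\|g(C)^{1/2}TQ_{\kappa,i}\|_\psi^2 .
\end{align*}
The right-hand side is the integral of $h(s)g(s')$ against a positive measure on $\R^2$.

Take $T=B^l-f(C)$, where $l\in\{1,2\}$ and $f$ is the function of Lemma \ref{lem:diag} for $\sbb^l$. By Lemma \ref{lem:free} and polynomial approximation, our measure converges weakly to $M_{\sbb^l-f(\scc)}$. Let $\delta_n\to0$ be non-negative, and let $N=N_{\kappa,i}$ be the spectral projection of $C$ for $\{s:|s-x_i/n|\leq\delta_n\}$. Lemma \ref{lem:diag} and the portmanteau theorem give
\begin{align*}
\sum_\kappa\sum_{i:\,x_i\in nI_0}\big\|NB^lQ-\langle\sbb^l\rangle_{x_i/n}Q\big\|_\psi^2\to0 .
\end{align*}
We call an error \textit{negligible} if the sum of its absolute values over these $\kappa,i$ tends to $0$. We have $NQ=Q$. By Cauchy--Schwarz, the case $l=2$ shows that $\|BQ\|^2_\psi=\langle\sbb^2\rangle_{x_i/n}\|Q\|^2_\psi$ up to a negligible error. The case $l=1$ shows the same for $\|NBQ\|_\psi^2=\langle\sbb\rangle_{x_i/n}^2\|Q\|_\psi^2$. Therefore
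\begin{align}\label{eq:far}
\|(1-N)BQ\|_\psi^2=v(x_i/n)\,\PP(\kappa)\,w_\kappa^+(x_i)+\text{negligible}.
\end{align}

The range of $BQ$ has type $\kappa+e_i$. We split it according to the type $\sigma=\kappa+e_i-e_j$ of the factor $V$. By \eqref{eq:eig}, $nC$ acts on the part with $j=i$ as $x_i$. It acts on the part with $j\neq i$ as $x_j-1$, which differs from $x_i$ because $\kappa+e_i$ is a signature. For $j\neq i$ we have $\Pi_\sigma BQ=\Pi_\sigma B\Pi_\kappa$, since $\kappa+e_i$ is the only type that occurs in both $V_\kappa\otimes\mathbb C^n$ and $V_\sigma\otimes\mathbb C^n$. Hence $\|\Pi_\sigma BQ\|_\psi^2=\mm(\kappa,\sigma)$. Now \eqref{eq:far} with $\delta_n=0$ is \eqref{eq:rates}. Comparing it with the case $\delta_n=3/\sqrt n$ gives \eqref{eq:near}.
\end{proof}

\subsection{A balance relation}

Let $\kappa$ be spherical and let $\sigma=\kappa+e_i-e_j$ be a signature, with $|x_i-x_j|\geq10$. Exactly one other spherical signature differs from $\sigma$ by a root, namely
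\begin{align*}
\kappa'=\sigma+e_i-e_j\quad\text{ if }\eps=1,\qquad\qquad\kappa'=\sigma+e_{i+1}-e_{j-1}\quad\text{ if }\eps=-1 .
\end{align*}
With $c=x_i(\kappa)$, the signature $\kappa'$ arises from $\kappa^c$ by an elementary move next to $x_j$.

\begin{lemma}\label{lem:balance}
We have $\mm(\kappa,\sigma)=\big(1+\mathcal O(|x_i-x_j|^{-1})\big)\,\mm(\kappa',\sigma)$, with an absolute implied constant.
\end{lemma}

\begin{proof}
Consider the matrices of vectors $U_{ab}=\Pi_\sigma B_{ab}\psi_\kappa$ and $U'_{ab}=\Pi_\sigma B_{ab}\psi_{\kappa'}$, with the inner product $\langle U,U'\rangle=\sum_{a,b}\langle U_{ab},U'_{ab}\rangle$. The map $\sharp$ is a unitary involution on such matrices. We have $U_{ab}+U'_{ab}=\Pi_\sigma B_{ab}\psi$, so \eqref{eq:sym} gives $U+U'=(U+U')^\sharp$. Since $\Tr(B\Pi_\sigma B)$ commutes with $U(n)$, we also have $\langle U,U'\rangle=0$. Pairing $U+U'=U^\sharp+U'^\sharp$ with $U$ and with $U'$, we find that
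\begin{align}\label{eq:UU}
\|U\|^2-\langle U^\sharp,U\rangle=\|U'\|^2-\langle U'^\sharp,U'\rangle .
\end{align}

Let us compute $\langle U^\sharp,U\rangle$. Put $E=nC$. The columns of $U$ lie in $\Pi_\sigma V\otimes\mathbb C^n$ and have type $\kappa+e_i=\sigma+e_j$. The columns of $U^T$ lie in $\Pi_\sigma V\otimes(\mathbb C^n)^*$ and have type $\kappa-e_j=\sigma-e_i$. By \eqref{eq:eig},
\begin{align}\label{eq:EU}
EU=(x_j-1)U,\qquad E^\sharp U^\sharp=(x_i+n)U^\sharp .
\end{align}
Since $\psi_\kappa$ is $H$-fixed, \eqref{eq:cov} gives $\pi(M)U=UM-MU$ whenever $M^\sharp=-M$. We have $(E-E^\sharp)_{ad}=\pi(e_{da}-e_{da}^\sharp)$, and therefore
\begin{align*}
\big((E-E^\sharp)U\big)_{ab}=\sum_d\big(Ue_{da}-e_{da}U-Ue_{da}^\sharp+e_{da}^\sharp U\big)_{db}
=\delta_{ab}\Tr U-nU_{ab}-\eps (U^\sharp)_{ab}+\eps U_{ab}.
\end{align*}
Here $\Tr U=0$, because $\Tr B$ is a scalar and $\sigma\neq\kappa$. Hence $E^\sharp U=(x_j-1+n-\eps)U+\eps U^\sharp$. We pair this with $U^\sharp$ and use \eqref{eq:EU} and the self-adjointness of $E^\sharp$. The result is
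\begin{align*}
\langle U^\sharp,U\rangle=\frac{\eps\,\|U\|^2}{x_i-x_j+1+\eps}.
\end{align*}
The same computation applies to $U'$, and the lemma follows from \eqref{eq:UU}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rev}}

Let $v^-(t)$ be the function $v$ of the dual problem, evaluated at $-1-t$ (see Remark \ref{rem:dual}). Consider the sum
\begin{align*}
\Sigma=\sum \mm(\kappa,\sigma)\,\frac{F_c(\kappa^c)}{v^-(c/n)}
\end{align*}
over all $\kappa$ and $\sigma=\kappa+e_i-e_j$ with $c=x_i\in nI_0$ and $|x_i-x_j|>\sqrt n$. By Lemma \ref{lem:rates},
\begin{align*}
\Sigma=\E\sum_c\frac{v(c/n)}{v^-(c/n)}\,w^+_\kappa(c)F_c(\kappa^c)+o(1).
\end{align*}

On the other hand, Lemma \ref{lem:balance} and the assumption on $F_c$ allow us to replace $\mm(\kappa,\sigma)F_c(\kappa^c)$ by $\mm(\kappa',\sigma)F_c(\kappa')$ in $\Sigma$. The cost is $\mathcal O(\delta)+o(1)$. The signature $\sigma$ arises from $\kappa'$ by moving a particle from $c+\eps+1$ to $c+\eps$ and moving a distant particle one step to the right. Every pair $(\kappa',\sigma)$ of this kind occurs at most once, and it does occur if the two particles are more than $2\sqrt n$ apart. The numbers $\mm$ are unchanged by duality. So the dual of Lemma \ref{lem:rates}, on a slightly larger interval, gives
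\begin{align*}
\Sigma=\E\sum_cw^-_\kappa(c+\eps)F_c(\kappa)+\mathcal O(\delta)+o(1).
\end{align*}
This is \eqref{eq:rev} with $v/v^-$ in place of $q$. Taking $F_c=\chi(c/n)$ with $\chi$ continuous and using \eqref{eq:LLN}, we see that $(v/v^-)\,d\nu^+=d\nu^-$ on $I_0$. Hence $v/v^-=q$.\qed

\section{Gibbs measures for dimers}\label{sec:gibbs}

\subsection{A uniqueness result}

A local limit has to remember the force exerted by distant particles. We therefore describe it by an analytic function, as in \cite{AiWa}. Let $\Omega=\{0,1\}^\Z\times\R$, with the product topology. We identify $(D,\gamma)\in\Omega$ with the real entire function $\xi$, defined up to a constant factor, for which
\begin{align*}
\frac{\xi'(z)}{\xi(z)}=\gamma+\sum_{y\in D}\Big(\frac1{z-y}+\frac y{1+y^2}\Big).
\end{align*}
Thus $D$ is the zero set of $\xi$, and $\gamma=\re(\xi'/\xi)(i)$.

Suppose that all runs of $D$ are finite and of even length, and let $L$ be a positive integer. Let $\Lambda$ be the interval $\Z\cap[-L,L]$, with an end point removed if it belongs to a dimer that sticks out of $[-L,L]$. Then $D\cap\Lambda$ is a union of dimers, say $N$ of them. We write
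\begin{align*}
\xi(z)=w(z)\prod_{y\in D\cap\Lambda}(z-y),
\end{align*}
where we may assume that $w>0$ on $\Lambda$. A set $Z\subset\Lambda$ is \textit{admissible} if it is a union of $N$ disjoint dimers. For any $Z\subset\Lambda$ we put
\begin{align*}
\xi_Z(z)=w(z)\prod_{y\in Z}(z-y),\qquad \wt(Z)=\prod_{\substack{y,y'\in Z\\ y<y'}}(y'-y)\prod_{y\in Z}w(y).
\end{align*}
The functions $\xi_Z$ with $Z$ admissible form the \textit{class} of $\xi$. The Borel sets that are unions of classes form a $\sigma$-algebra $\mathcal F_L$, which decreases with $L$.

\begin{definition}\label{def:gibbs}
A random $\xi\in\Omega$ is a \emph{Gibbs state} with density $\rho$, where $\rho$ is a random variable in $(0,1)$, if
\begin{itemize}
\item[(G1)] $(\xi'/\xi)(i\eta)\to-i\pi\rho$ in probability as $\eta\to\infty$,
\item[(G2)] almost surely all runs of $D$ are finite and of even length,
\item[(G3)] for every $L$, the conditional probability of $\xi_Z$ given $\mathcal F_L$ is proportional to $\wt(Z)$.
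\end{itemize}
\end{definition}

\begin{theorem}\label{thm:unique}
For a Gibbs state with density $\rho$, the probability that there are dimers at $a_1<\dots<a_r$ equals $\E\Pf_aS_\rho$.
\end{theorem}

No translation invariance is assumed. Conditioning on the exterior of a large window is the point of view of \cite{KuMi, DeHaLeMa}. For characterizations of the continuous sine processes by Gibbs or loop equations we refer to \cite{As, BoHu}. We do not use these results.

\subsection{Behavior of $\xi$ on large circles}

We normalize $|\xi(i)|=1$. For an integer $x$ we put $\xi^*(x)=|\xi(x)|$ if $x\notin D$, and $\xi^*(x)=|\xi'(x)|$ if $x\in D$.

\begin{lemma}\label{lem:growth}
Assume only (G1). There is a deterministic sequence $L\to\infty$ along which, almost surely,
\begin{itemize}
\item[(a)] $\log|\xi(z)|=\pi\rho|\im z|+o(L)$, uniformly for $|z|\leq2L$ with $\operatorname{dist}(z,\Z)\geq\frac12$,
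\item[(b)] $\log\xi^*(x)=o(L)$, uniformly for integers $|x|\leq L$,
\item[(c)] each of the intervals $[0,L]$ and $[-L,0]$ contains $\rho L+o(L)$ points of $D$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $g=\xi'/\xi$. Since $D\subset\Z$, in the upper half-plane we have
\begin{align}\label{eq:comp}
0\leq\partial_y\log|\xi(x+iy)|=-\im g(x+iy)\leq\partial_y\log|\sin\pi(x+iy)| .
\end{align}
Choose the sequence such that $g(iLs)\to-i\pi\rho$ almost surely for all rational $s>0$. By Vitali's theorem $g(Lz)\to-i\pi\rho$ locally uniformly for $\im z>0$. The imaginary part of this limit relation gives (c).

Fix $\delta>0$. Integrating $g$ shows that $\log|\xi(z)|-\pi\rho\im z$ varies by $o(L)$ on $\{|z|\leq3L,\ \im z\geq\delta L\}$. By \eqref{eq:comp}, moving vertically from height $\delta L$ down to a point at distance at least $\frac12$ from $\Z$ changes $\log|\xi|$ by $\mathcal O(\delta L+1)$. This applies to the point $i$ in particular. Letting $\delta\to0$ and using the symmetry in the real line, we obtain (a). For (b) we use \eqref{eq:comp} after removing the zero at $x$ from $\sin\pi z$, and also from $\xi$ if $x\in D$. This adds an error $\mathcal O(\log L)$.
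\end{proof}

From now on $L$ runs through this sequence, and we fix a $\xi$ for which (a)--(c) and (G2) hold. We consider the space
\begin{align*}
\mathcal P=\{wp:\ p\text{ is a polynomial of degree less than }2N\}.
\end{align*}
The next lemma says that $\mathcal P$ behaves as the space of functions with frequencies in $[-\pi\rho,\pi\rho]$.

\begin{lemma}\label{lem:contour}
Let $f$ be entire with $f(z)=\mathcal O(e^{b|\im z|})$. Fix $x\in\Z$ and $\delta>0$, and put $f_L(z)=f(z)e^{-\delta(z-x)^2/L}$.
\begin{itemize}
\item[(a)] If $b+3\delta<\pi\rho$, then there is an $h\in\mathcal P$ with $|f_L-h|\leq e^{-\delta L+o(L)}$ on $\Lambda$.
\item[(b)] If $b+3\delta<\pi(1-\rho)$, then $\big|\sum_{y\in\Lambda}(-1)^yh(y)f_L(y)\big|\leq e^{-\delta L+o(L)}\max_\Lambda|h|$ for all $h\in\mathcal P$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the circle with diameter $[\min\Lambda-\frac12,\max\Lambda+\frac12]$. It has distance $\frac12$ from $\Z$, and on it
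\begin{align*}
|f_L(\zeta)|\leq\exp\big((b+3\delta)|\im\zeta|-\delta L+\mathcal O(1)\big).
\end{align*}
For (a) we take $h$ to be the interpolant of $f_L$ on $D\cap\Lambda$. By the residue theorem,
\begin{align*}
h(z)=\sum_{y\in D\cap\Lambda}\frac{f_L(y)\,\xi(z)}{\xi'(y)(z-y)},\qquad
f_L(z)-h(z)=\frac{\xi(z)}{2\pi i}\oint_\Gamma\frac{f_L(\zeta)\,d\zeta}{\xi(\zeta)(\zeta-z)}
\end{align*}
for $z$ inside $\Gamma$. Lemma \ref{lem:growth} then gives the estimate.

Any $h\in\mathcal P$ equals its own interpolant. So $|h(\zeta)|\leq e^{\pi\rho|\im\zeta|+o(L)}\max_\Lambda|h|$ on $\Gamma$, again by Lemma \ref{lem:growth}. The sum in (b) equals $\frac1{2i}\oint_\Gamma h(\zeta)f_L(\zeta)\,d\zeta/\sin\pi\zeta$, and (b) follows.
\end{proof}

\subsection{The conditional kernel}

Let $\mathcal Z$ be the sum of $\wt(Z)$ over all admissible $Z$. For $x,y\in\Lambda$ we define
\begin{align}\label{eq:R}
R_L(x,y)=\frac1{\mathcal Z}\sum_{Z'}\wt(Z')\,\xi_{Z'}(x)\,\xi_{Z'}(y),\qquad S_L(x,y)=(y-x)R_L(x,y).
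\end{align}
Here $Z'$ runs through the unions of $N-1$ disjoint dimers in $\Lambda$. We have $(x-a)(x-a-1)\geq0$ for integers $x$ and $a$, so $\xi_{Z'}\geq0$ on $\Lambda$. Hence $R_L$ has non-negative entries. It is also positive semi-definite, and $R_L(x,\cdot)\in\mathcal P$.

The conditional measure in (G3) is a discrete symplectic ensemble \cite{BoSt}, and $S_L$ is its kernel. We recall why. Let $\ell_x\in\mathcal P^*$ be evaluation at $x$, and let $\Theta=\sum_{a,a+1\in\Lambda}\ell_a\wedge\ell_{a+1}$. In the basis $w,wz,wz^2,\dots$, Vandermonde's formula gives
\begin{align*}
\frac{\Theta^N}{N!}=\mathcal Z,\qquad \ell_x\wedge\ell_y\wedge\frac{\Theta^{N-1}}{(N-1)!}=\mathcal Z\,S_L(x,y).
\end{align*}
So $S_L$ is the kernel of the inverse of the skew form $\Theta$. This means that
\begin{align}\label{eq:repr}
\sum_{y\in\Lambda}S_L(x,y)\big(h(y-1)-h(y+1)\big)=h(x),\qquad h\in\mathcal P,
\end{align}
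where $h$ is replaced by $0$ outside $\Lambda$. The formula for the minors of a Pfaffian gives
\begin{align}\label{eq:condPf}
\PP(\text{dimers at }a_1,\dots,a_r\mid\mathcal F_L)=\Pf_aS_L .
\end{align}

To combine \eqref{eq:repr} with Lemma \ref{lem:contour} we need a rough bound.

\begin{lemma}\label{lem:rough}
We have $R_L(x,y)\leq e^{o(L)}$, uniformly for $x,y\in\Lambda$.
\end{lemma}

\begin{proof}
For admissible $Z$ we put $\sigma=\mathbf 1_Z-\mathbf 1_{D\cap\Lambda}$ and $u_Z(x)=\sum_{y\neq x}\sigma(y)\log|x-y|$. Then
\begin{align}\label{eq:energy}
\log\xi_Z^*(x)=\log\xi^*(x)+u_Z(x),\qquad
\log\frac{\wt(Z)}{\wt(D\cap\Lambda)}=\sum_x\sigma(x)\log\xi^*(x)+\frac12\sum_x\sigma(x)u_Z(x).
\end{align}
The first sum is $o(L^2)$ by Lemma \ref{lem:growth}(b). Let $\|u_Z\|$ be the maximum of $|u_Z|$ on $\Lambda$. It is $\mathcal O(L)$, since $\sum\sigma=0$.

We claim that for every $\delta>0$ there is a $c>0$ such that $\|u_Z\|\geq\delta L$ implies $\sum\sigma u_Z\leq-cL^2$ for large $L$. Take any sequence of sets $Z$ with $\|u_Z\|\geq\delta L$. Along a subsequence, the step functions $\sigma(\lfloor Ls\rfloor)$ converge in the weak-$*$ sense to a bounded function $\sigma_\infty$ on $[-1,1]$ with integral $0$. The functions $u_Z(\lfloor Ls\rfloor)/L$ converge uniformly to $\int\sigma_\infty(s')\log|s-s'|\,ds'$, so $\sigma_\infty\neq0$. Then $L^{-2}\sum\sigma u_Z$ tends to $\iint\sigma_\infty(s)\sigma_\infty(s')\log|s-s'|\,ds\,ds'$. This is negative, by the strict positivity of logarithmic energy for neutral charges. The claim follows.

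There are at most $2^{2L+1}$ admissible sets. The claim and \eqref{eq:energy} therefore give
\begin{align}\label{eq:expmom}
\frac1{\mathcal Z}\sum_Z\wt(Z)\,e^{4\|u_Z\|}\leq e^{o(L)} .
\end{align}

Now take a $Z'$ as in \eqref{eq:R}. Choose two points $d<d'$ of $\Lambda\setminus Z'$ with no other such point between them. The points between $d$ and $d'$ form complete dimers, so $Z=Z'\cup\{d,d'\}$ is admissible. We have $\xi_{Z'}\leq\xi_Z^*$ on $\Lambda$, and
\begin{align*}
\wt(Z)=(d'-d)\wt(Z')\,\xi_{Z'}(d)\,\xi_{Z'}(d')=\frac{\wt(Z')\,\xi_Z^*(d)\,\xi_Z^*(d')}{d'-d}.
\end{align*}
Hence $\wt(Z')\xi_{Z'}(x)\xi_{Z'}(y)\leq\wt(Z)e^{4\|u_Z\|+o(L)}$. Each $Z$ arises from at most $(2L+1)^2$ sets $Z'$, so the lemma follows from \eqref{eq:expmom}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unique}}

By \eqref{eq:condPf} and dominated convergence, it suffices to prove that $S_L\to S_\rho$ pointwise, almost surely. We write $k=\pi\rho$.

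\medskip\noindent\textit{Step 1: compactness.} Let $f$ and $\delta$ be as in Lemma \ref{lem:contour}(a). By \eqref{eq:repr} and Lemma \ref{lem:rough},
\begin{align}\label{eq:repr2}
\sum_{y\in\Lambda}S_L(x,y)\big(f_L(y-1)-f_L(y+1)\big)=f(x)+o(1).
\end{align}
The function $\phi(s)=\int_s^\infty(t-\sin t)^2t^{-5}dt$ is even and entire, and $\phi(z)=\mathcal O(e^{2|\im z|})$. For $s\geq0$ it is positive and satisfies $-\phi'(s)\geq cs(1+s)^{-4}$ with $c>0$. We take $f(z)=\phi((z-x)/T)$ in \eqref{eq:repr2}, with $T$ large and $\delta$ small. Since $R_L\geq0$, all terms of the sum are non-negative. Writing $d=|y-x|$, we obtain
\begin{align}\label{eq:apriori}
\sum_{y\in\Lambda}R_L(x,y)\,\frac{d^2\,e^{-\delta d^2/L}}{(1+d/T)^4}\leq C_0T^2
\end{align}
for large $L$, where $C_0$ is an absolute constant. So $R_L(x,y)$ is bounded for fixed $y\neq x$. Lemma \ref{lem:contour}(b), with $h=R_L(x,\cdot)$ and a rapidly decreasing $f$ with $f(x)\neq0$, then shows that $R_L(x,x)$ is bounded too.

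Let $R$ be the pointwise limit of $R_L$ along a subsequence, and let $S(x,y)=(y-x)R(x,y)$. The kernel $R$ is positive semi-definite. By \eqref{eq:apriori},
\begin{align}\label{eq:growthS}
\sum_{|y-x|\leq T}|y-x|\,|S(x,y)|=\mathcal O(T^2)\qquad\text{as }T\to\infty .
\end{align}

\medskip\noindent\textit{Step 2: Fourier analysis.} If $f$ has a smooth, compactly supported Fourier transform, then \eqref{eq:apriori} controls the tails of the sums in \eqref{eq:repr2} and in Lemma \ref{lem:contour}(b). So we may pass to the limit in both. From Lemma \ref{lem:contour}(b) we learn that the Fourier transform of $R(x,\cdot)$, a distribution on $\R/2\pi\Z$, is supported in $[-k,k]$. The same then holds for $S(x,\cdot)$. From \eqref{eq:repr2} we get
\begin{align*}
\sum_{y\in\Z}S(x,y)\big(f(y-1)-f(y+1)\big)=f(x)\qquad\text{whenever }\hat f\in C_c^\infty((-k,k)).
\end{align*}
The kernel $S_\rho$ is bounded and has both properties, because $S_\rho(x,y+1)-S_\rho(x,y-1)=\frac{\sin k(y-x)}{\pi(y-x)}$.

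It follows that the Fourier transform of $(S-S_\rho)(x,\cdot)$ is supported in $\{0,k,-k\}$. By \eqref{eq:growthS} it contains no derivatives of point masses. So $(S-S_\rho)(x,\cdot)$ is a linear combination of $1$, $\cos ky$ and $\sin ky$. These are linearly independent on $\Z$, since $0<k<\pi$. As $S-S_\rho$ is real and antisymmetric, we conclude that
\begin{align}\label{eq:form}
S(x,y)=S_\rho(x,y)+c_1\sin k(y-x)+\re\big(c_2(e^{iky}-e^{ikx})\big)
\end{align}
for some $c_1\in\R$ and $c_2\in\mathbb C$.

\medskip\noindent\textit{Step 3: $c_1=0$.} Let $\mathcal F_\infty=\bigcap_L\mathcal F_L$. By \eqref{eq:condPf} and the reverse martingale theorem, almost surely $S(a,a+1)=\PP(\text{dimer at }a\mid\mathcal F_\infty)$ for all $a$. The variable $\rho$ is $\mathcal F_\infty$-measurable. By Lemma \ref{lem:growth}(c) and conditional dominated convergence, the average of $S(a,a+1)$ over $|a|\leq L$ tends to $\rho/2$ almost surely. By \eqref{eq:form} it tends to $\rho/2+c_1\sin k$. Hence $c_1=0$.

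\medskip\noindent\textit{Step 4: $c_2=0$.} Put $\varkappa(s)=\frac1{4\pi}\int_{|s|}^k dt/\sin t$. For $y\neq x$, dividing \eqref{eq:form} by $y-x$ gives
\begin{align*}
R(x,y)=\int_{-k}^k\varkappa(s)e^{is(y-x)}ds+\re\Big(ic_2\int_0^ke^{i(k-s)x+isy}ds\Big).
\end{align*}
This also holds for $y=x$, because the Fourier transforms in $y$ of both sides are supported in $[-k,k]$. Positive semi-definiteness of $R$ now says that
\begin{align*}
\int_{-k}^k\varkappa(s)|\Psi(s)|^2ds+\re\Big(ic_2\int_0^k\overline{\Psi(s-k)}\,\Psi(s)\,ds\Big)\geq0
\end{align*}
for all smooth $2\pi$-periodic $\Psi$. Concentrating $\Psi$ near $s$ and $s-k$, we find that $|c_2|^2\leq4\varkappa(s)\varkappa(k-s)$ for $0<s<k$. As $s\to0$ the right-hand side is $\mathcal O(s\log(1/s))$. Hence $c_2=0$.

Every subsequential limit of $S_L$ thus equals $S_\rho$, which proves the theorem.\qed

\section{Proof of the main result}\label{sec:proof}

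\subsection{Behavior of $Y_\kappa$ close to the real line}

The law of large numbers describes $Y_\kappa$ at a distance of order $n$ from the real line. To verify (G1) we need it at a distance of order $1$.

\begin{proposition}\label{prop:local}
For every $\delta>0$ we have
\begin{align*}
\lim_{\eta\to\infty}\limsup_{n\to\infty}\frac1n\sum_{x\in\Z\cap nI_0}\PP\big(|Y_\kappa(x+i\eta)-Y(x/n)|>\delta\big)=0 .
\end{align*}
\end{proposition}

\begin{proof}
Take $\chi\in C_c^\infty(I)$ with $0\leq\chi\leq1$ and $\chi=1$ near $I_0$. We extend $q$ from the support of $\chi$ to a smooth positive function on $\R$ that is constant outside a compact set. Consider the signed measure
\begin{align*}
s_\kappa=\sum_c\chi(c/n)\big(q(c/n)w^+_\kappa(c)-w^-_\kappa(c)\big)\delta_c,
\end{align*}
and let $P_\eta(x)=\frac1\pi\frac{\eta}{x^2+\eta^2}$ with $\eta\geq1$. We first show that
\begin{align}\label{eq:L1}
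\limsup_{n\to\infty}\E\|P_\eta*s_\kappa\|_{L^1(\R)}=\mathcal O(1/\eta).
\end{align}

By \eqref{eq:Y}, and up to an error of $L^1$ norm $o(1)$,
\begin{align*}
(P_\eta*s_\kappa)(x)=\frac{\chi(x/n)}{\pi n}\,|\im Y_\kappa(x+i\eta)|\,\Big(q(x/n)-|Y_\kappa(x+i\eta)|^{-2}\Big).
\end{align*}
The right-hand side has the sign of $u_\kappa(x)=\log\big(q(x/n)^{1/2}|Y_\kappa(x+i\eta)|\big)$. Where $|u_\kappa|\leq1/\eta$, it is $\mathcal O(\chi(x/n)/(n\eta))$. Let $\phi(u)=\max(-1,\min(1,\eta u))$ and $\tilde F_c(\kappa)=\int P_\eta(x-c)\phi(u_\kappa(x))\,dx$. Then
\begin{align*}
\|P_\eta*s_\kappa\|_{L^1}\leq\sum_cs_\kappa(\{c\})\tilde F_c(\kappa)+\mathcal O(1/\eta)+o(1).
\end{align*}
Moving a particle from $y$ to $y+2$ multiplies $Y_\kappa(z)$ by $1+2(z-y-2)^{-1}(z-y+1)^{-1}$. So any elementary move changes $u_\kappa$ by $\mathcal O(\eta^{-2})$ and $\tilde F_c$ by $\mathcal O(1/\eta)$. We also have $\tilde F_{c+1}-\tilde F_c=\mathcal O(1/\eta)$. Proposition \ref{prop:rev} with $F_c=\chi(c/n)\tilde F_c$, on an interval that contains the support of $\chi$, now gives \eqref{eq:L1}.

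Next consider
\begin{align*}
\Xi(t)=n\int\frac{ds_\kappa(c)}{nt+i\eta-c}=\int\frac{\chi(s)\big(q(s)\,d\nu^+_\kappa(s)-d\nu^-_\kappa(s)\big)}{t+i\eta/n-s}.
\end{align*}
The weak type $(1,1)$ inequality for the Hilbert transform, applied to $P_\eta*s_\kappa$, shows that for any $\delta'>0$ the set $\{t:|\Xi(t)|>\delta'\}$ has Lebesgue measure $\mathcal O(\|P_\eta*s_\kappa\|_{L^1}/\delta')$. We add and subtract the values of $\chi q$ and $\chi$ at $t$. Abbreviating $Y_\kappa=Y_\kappa(nt+i\eta)$, we get
\begin{align*}
\Xi(t)=\chi(t)\big(q(t)(Y_\kappa-1)-(1-1/Y_\kappa)\big)+h_n(t).
\end{align*}
By \eqref{eq:LLN} and the smoothness of $\chi$ and $q$, the remainder $h_n$ converges in $L^1(dt\times\PP)$ on bounded intervals to
\begin{align*}
h(t)=\int\frac{(\chi q)(s)-(\chi q)(t)}{t-s}\,d\nu^+(s)-\int\frac{\chi(s)-\chi(t)}{t-s}\,d\nu^-(s).
\end{align*}
The same decomposition of the zero measure $\chi(q\,d\nu^+-d\nu^-)$ gives $h=-\chi\,(q(Y-1)-(1-1/Y))$ on $I$. Where $\chi=1$, we thus have
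\begin{align*}
\Xi-(h_n-h)=q\,(Y_\kappa-Y)+\frac1{Y_\kappa}-\frac1Y=q\,(Y_\kappa-Y)\,\frac{Y_\kappa-\overline Y}{Y_\kappa}.
\end{align*}
The last fraction is bounded away from $0$, because $\im Y_\kappa<0$ while $\im\overline Y$ has a positive lower bound. Together with \eqref{eq:L1}, this proves the proposition with an integral over $x$ instead of a sum. Since $(\log Y_\kappa)'(x+i\eta)=\mathcal O(1/\eta)$, we may pass to integers $x$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Suppose that \eqref{eq:main} fails. Then there are a $\delta>0$ and, along a subsequence, sets $\mathcal S_n\subset\Z\cap nI_0$ with $|\mathcal S_n|\geq\delta n$ on which the difference in \eqref{eq:main} has a fixed sign and absolute value at least $\delta$. Choose $x$ uniformly from $\mathcal S_n$, independently of $\kappa$. We put $t=x/n$ and
\begin{align*}
p(z)=p_{\kappa,x}(z)=q(t)^{z/2}\prod_{i=1}^n(x+z-x_i)\in\Omega .
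\end{align*}

\medskip\noindent\textit{Step 1: the limit, and conditions (G1) and (G2).} With $g=p'/p$ we have
\begin{align}\label{eq:pY}
q(t)^{1/2}\,Y_\kappa(x+z)=\frac{p(z+1)}{p(z)}=\exp\int_0^1g(z+s)\,ds .
\end{align}
For $\im z>0$ the integral has imaginary part in $(-\pi,0)$, and $g'(z)=\mathcal O(1/\im z)$ for $\im z\geq1$. We also have $q(t)^{1/2}Y(t)=e^{-i\pi\varrho(t)}$. Proposition \ref{prop:local} therefore shows that $g(i\eta)+i\pi\varrho(t)\to0$ in probability, when first $n\to\infty$ and then $\eta\to\infty$. Since $|g(i)-g(i\eta)|=\mathcal O(\log\eta)$, the laws of $(t,p)$ are tight on $I_0\times\Omega$. We pass to a limit along a further subsequence and denote it again by $(t,p)$.

Put $\xi=p$ if $\eps=-1$, and $\xi(z)=\sin(\pi z)/p(z)$ if $\eps=1$. In both cases $\xi\in\Omega$ satisfies (G1) with $\rho=\rho(t)$. Its finite runs have even length, since that is a closed condition. It has no infinite runs, by Lemma \ref{lem:growth}(c). So (G2) holds.

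\medskip\noindent\textit{Step 2: condition (G3).} For $a\in\Z$ we define continuous functions on $\Omega$ by
\begin{align*}
r_a^+(p)=\Res_{z=a}\frac{p(z+1)}{p(z)},\qquad r_a^-(p)=-\Res_{z=a}\frac{p(z)}{p(z+1)}.
\end{align*}
At finite $n$ we have $n\,w^\pm_\kappa(x+a)=q(t)^{\mp1/2}r^\pm_a(p)$, by \eqref{eq:Y} and \eqref{eq:pY}. Put $y=a$ if $\eps=1$ and $y=a-1$ if $\eps=-1$. The move $\kappa\mapsto\kappa^{x+a}$ replaces $p$ by
\begin{align*}
p^a(z)=p(z)\,\frac{z-y-2}{z-y}.
\end{align*}

Let $F\in C_c(\Omega)$. We apply Proposition \ref{prop:rev} to a suitable multiple of the functions
\begin{align*}
F_{x+a}(\kappa)=\mathbf 1_{\mathcal S_n}(x)\,q(x/n)^{-1/2}F(p_{\kappa,x}).
\end{align*}
A move at distance at least $\frac12\sqrt n$ from $x+a$ changes the zero set only far away, and it changes $\gamma$ by $o(1)$. So it changes $F$ by $o(1)$, uniformly. The functions $r_a^+(p)F(p^a)$, extended by $0$ where the move is impossible, and $r^-_{a+\eps}(p)F(p)$ are continuous and bounded. In the limit we obtain
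\begin{align}\label{eq:exact}
\E\big[r_a^+(p)F(p^a)\big]=\E\big[r^-_{a+\eps}(p)F(p)\big].
\end{align}
Almost surely, $r_a^+\neq0$ exactly when the move is possible, and $r^-_{a+\eps}\neq0$ exactly when its inverse is possible. Hence \eqref{eq:exact} says that the limit law is quasi-invariant under $p\mapsto p^a$. Evaluating the residues, we find in both cases that the ratio of the probabilities of $p^a$ and $p$ is
\begin{align*}
\frac{r_a^+(p)}{r^-_{a+\eps}(p^a)}=\frac{|p(y+2)|}{2|p'(y)|}.
\end{align*}

For $\eps=-1$ a zero of $\xi=p$ moves from $y$ to $y+2$, and this ratio is the ratio of the weights $\wt$. For $\eps=1$ a zero of $\xi$ moves from $y+2$ to $y$. The ratio of the weights is then $|\xi(y)|/(2|\xi'(y+2)|)$, which is the same number. Any two admissible sets are connected by shifts of single dimers by one step inside $\Lambda$. So (G3) holds.

\medskip\noindent\textit{Step 3: conclusion.} By Theorem \ref{thm:unique}, the limit has dimers at $a_1,\dots,a_r$ with probability $\E\Pf_aS_{\rho(t)}$. The indicator of this event is continuous at every configuration with finite runs, and $\Pf_aS_{\rho(t)}$ is continuous in $t$. Hence the average over $\mathcal S_n$ of the difference in \eqref{eq:main} tends to $0$. This contradicts the choice of $\mathcal S_n$.\qed

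\section{Examples}\label{sec:examples}

\subsection{Products of several zonal polynomials}

Since Theorem \ref{thm:main} imposes no local condition on the factors, it can be iterated.

\begin{corollary}
Fix $l\geq2$. Let $\lambda^{(1)},\dots,\lambda^{(l)}$ be spherical signatures with entries of size $\mathcal O(n)$, such that $\nu^+_{\lambda^{(j)}}$ converges to a measure $\alpha_j$ that is not a point mass. Define $\PP$ by $\Phi_{\lambda^{(1)}}\cdots\Phi_{\lambda^{(l)}}=\sum_\kappa\PP(\kappa)\Phi_\kappa$. Then \eqref{eq:main} holds, with $Y=1+G_{\alpha_1\boxplus\dots\boxplus\alpha_l}$.
\end{corollary}

\begin{proof}
Let $\lambda$ be the random signature given by the first $l-1$ factors. By \eqref{eq:LLN} and induction, $\nu^+_\lambda$ converges in probability to $\alpha_1\boxplus\dots\boxplus\alpha_{l-1}$. This measure has positive variance. Every subsequence has a further subsequence along which the convergence is almost sure. Along it we apply Theorem \ref{thm:main} conditionally on $\lambda$, and then dominated convergence.
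\end{proof}

\subsection{Two rectangles}\label{sec:rect}

Let $n$ be divisible by $6$. Let $\lambda=\mu$ have $n/3$ entries equal to $n$ and the remaining entries equal to $0$. This signature is spherical for both values of $\eps$. From \eqref{eq:Y} we get $\alpha=\beta=\frac12(\delta_1+\delta_{-1/3})$, so $\alpha\boxplus\beta$ is the arcsine law on $[-\frac23,2]$. The whole interval $I=(-\frac23,2)$ is in the bulk, and Theorem \ref{thm:main} applies with
\begin{align*}
\varrho(t)=\frac1\pi\arctan\frac1{\sqrt{(2-t)(t+\frac23)}} .
\end{align*}

By the Littlewood--Richardson rule for rectangles \cite{Ok}, every constituent $V_\kappa$ of $V_\lambda\otimes V_\lambda$ satisfies $\kappa_i+\kappa_{2n/3+1-i}=2n$ for $i\leq2n/3$, and $\kappa_i=0$ for $i>2n/3$. So the first $2n/3$ particles are symmetric about the point $\frac{2n}3+\frac12$. In particular, the site $\frac{2n}3$ belongs to $D(\kappa)$ if and only if its right neighbor does.

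The process with kernel $S_\rho$ is stationary and has density $\rho\in(0,1)$ and finite runs. It therefore contains $0$ but not $1$ with positive probability. We conclude that the local limit of Theorem \ref{thm:main} fails at $x=\frac{2n}3$, even though $t=\frac23$ lies in the bulk and $\varrho$ is analytic there. Under Assumption \ref{as:main} an exceptional set of sites is thus unavoidable.

\end{document}
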